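\documentclass[reqno, oneside]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}
\usepackage[a4paper]{geometry}

\theoremstyle{definition}
\newtheorem{nul}{}[section]
\newtheorem{dfn}[nul]{Definition}
\newtheorem{rmk}[nul]{Remark}
\newtheorem{cnstr}[nul]{Construction}
\newtheorem{ntn}[nul]{Notation}

\theoremstyle{plain}
\newtheorem{thm}[nul]{Theorem}
\newtheorem{prop}[nul]{Proposition}
\newtheorem{lem}[nul]{Lemma}
\newtheorem{cor}[nul]{Corollary}

\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spaces}{\mathcal{S}}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
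\newcommand{\cU}{\mathcal{U}}
\newcommand{\Oi}{\Omega^{\infty}}
\newcommand{\Si}{\Sigma^{\infty}}

\begin{document}

\begin{abstract}
We construct a functor from pointed spaces to spectra which recovers every $p$-complete finite spectrum from its zeroth space, as the Bousfield--Kuhn functor does for $T(n)$-local spectra. We also show that the $p$-adic Spanier--Whitehead dual of an arbitrary spectrum depends only on its zeroth space, and is functorial up to homotopy for all pointed maps. It follows that $\Oi$ is faithful on finite spectra, and that a map into the zeroth space of a $p$-complete finite spectrum is an infinite loop map as soon as it commutes with transfers.
\end{abstract}

\title{The Bousfield--Kuhn functor of infinite height}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $X$ be a spectrum. Its zeroth space $\Oi X$ forgets the negative homotopy groups of $X$ and, as a bare pointed space, it also forgets how to add. In general neither can be reconstructed. Complex $K$-theory is a familiar exception: by Bott periodicity, its deloopings are already present among the loop spaces of $\Z\times BU$.

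Bousfield and Kuhn found that every monochromatic layer of stable homotopy theory behaves in this way.\footnote{We fix a prime $p$ for the whole paper.}

\begin{thm}[Bousfield, Kuhn \cite{Bou87, Kuhn89, Bou01}]\label{thm:bk}
For each $n\geq 1$, there is a functor $\Phi_n:\Spaces_*\to\Sp$ from pointed spaces to spectra and a natural equivalence $\Phi_n\Oi X\simeq L_{T(n)}X$.
\end{thm}

Kuhn deduced from this the vanishing of $T(n)$-local Tate constructions \cite{Kuhn04}, which says that $\Sp_{T(n)}$ is $1$-semiadditive. Both properties seem to belong to a single chromatic height. Indeed, Carmeli--Schlank--Yanovski prove that if $R$ is a nonzero $p$-local homotopy ring and $\Sp_R$ is $1$-semiadditive, or if $\Oi:\Sp_R\to\Spaces_*$ has a left inverse, then $\Sp_{K(n)}\subset\Sp_R\subset\Sp_{T(n)}$ for some $n$ \cite[Theorem B]{CSYTele}. It was therefore a surprise that the $p$-complete sphere $\bS_p$, in which all heights are glued together, takes part in the first of these two phenomena.

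\begin{thm}[Yuan \cite{Yuan}]\label{thm:yuan}
The ring $\bS_p$ underlies a commutative algebra in the universal stable $\infty$-semiadditive $\infty$-category of height $1$ defined in \cite{CSYHeight}.
\end{thm}

The subject of this paper is that it also takes part in the second. Call a spectrum \emph{$p$-adically finite} if it lies in the thick subcategory generated by $\bS_p$. The $p$-completion of any finite spectrum is an example.

\begin{thm}\label{thm:functor}
There is a functor of $\infty$-categories $\Phi_\infty:\Spaces_*\to\Sp$, together with a natural transformation
\[
\eta_X: X\to\Phi_\infty\Oi X
\]
defined for all spectra $X$, such that:
\begin{enumerate}
\item $\eta_X$ is an equivalence whenever $X$ is $p$-adically finite.
\item $\Phi_\infty$ sends every connected cover $\tau_{\geq d}Z\to Z$ to an equivalence.
\end{enumerate}
\end{thm}

No connectivity is assumed in (1), and all the cells of $X$ may lie in negative dimensions. Theorem \ref{thm:bk} extracts the chromatic layers of a finite spectrum from its zeroth space one at a time. Theorem \ref{thm:functor} extracts the whole spectrum, including the data which glues the layers together.

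Theorem \ref{thm:bk} also says something about an arbitrary spectrum $X$: if $Y$ is $T(n)$-local, then the mapping spectrum $\map(X,Y)$ is a functor of the space $\Oi X$. Our second main result is the corresponding statement for $Y=\bS_p$, at the level of homotopy categories. We write $DX=\map(X,\bS_p)$.

\begin{thm}\label{thm:dual}
Let $X$ and $X'$ be arbitrary spectra. To each homotopy class of pointed maps $f:\Oi X\to\Oi X'$ one can assign a homotopy class of maps of spectra
\[
f^*: DX'\to DX
\]
in such a way that $(f'\circ f)^*=f^*\circ f'^*$, and $(\Oi g)^*=Dg$ for every map of spectra $g$. In particular, if $\Oi X$ and $\Oi X'$ are equivalent as pointed spaces, then $DX\simeq DX'$.
\end{thm}

Both proofs rest on the Segal conjecture, proved by Carlsson \cite{Carlsson}. The role played by a $v_n$-self map in Theorem \ref{thm:bk} is taken by the circle transfer, which exhibits $\Sigma\bS_p$ as a retract of $\bS_p^{BS^1}$. For $p$-adically finite $Y$, the delooping $\Oi\Sigma Y$ is thus a retract of the space $\Map(BS^1,\Oi Y)$. The transfer itself is a stable map, and arbitrary maps of spaces do not respect it. They do respect the retraction, because it can be described using only the quotients of the circle and the translations of $BS^1$. Theorem \ref{thm:functor} is proved in Section \ref{sec:functor} and Theorem \ref{thm:dual} in Section \ref{sec:dual}.

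\subsection{Applications}\label{sub:app}

Freyd's generating hypothesis \cite{Freyd} asserts that maps of finite spectra are detected on homotopy groups. We obtain the weaker statement that they are detected on zeroth spaces, together with its analogue for objects.

\begin{cor}\label{cor:freyd}
Let $X$ and $X'$ be finite spectra and let $d\geq 0$.
\begin{enumerate}
\item A map $g:X\to X'$ is null if the map of spaces $\tau_{\geq d}\Oi g$ is null.
\item If the pointed spaces $\tau_{\geq d}\Oi X$ and $\tau_{\geq d}\Oi X'$ are equivalent, then $X$ and $X'$ are equivalent after completion at any prime.
\end{enumerate}
\end{cor}
\begin{proof}
A bounded above spectrum has a desuspension whose zeroth space is contractible, so Theorem \ref{thm:dual} recovers the known fact that its dual vanishes. Hence $DX\simeq D\tau_{\geq d}X$. Now apply the theorem to $\tau_{\geq d}X$ and $\tau_{\geq d}X'$. In case (1) we get $Dg=0$, so $g$ vanishes in $[X,X']\otimes\Z_p$. This holds for every $p$, and $[X,X']$ is finitely generated, so $g=0$. In case (2) we get $DX\simeq DX'$, and we dualize once more.
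\end{proof}

Hovey observed that Hopkins' chromatic splitting conjecture would force maps of finite spectra to be detected by their $K(n)$-localizations \cite{Hovey}. Combined with Theorem \ref{thm:bk}, this would give (1). Our argument is unconditional, but it does not prove that stronger detection statement, nor the generating hypothesis.

Next, let $Q=\Oi\Si$ and let $\xi_X:Q\Oi X\to\Oi X$ be the structure map. A pointed map $h:\Oi X\to\Oi Y$ \emph{commutes with transfers} if $h\circ\xi_X\simeq\xi_Y\circ Qh$. The transfer conjecture predicts that such homotopy-level data suffices for infinite delooping. It is false in general \cite{KL}, while Madsen--Snaith--Tornehave proved it for maps between $K$-theory spaces \cite{MST}.

\begin{cor}\label{cor:transfer}
Let $X$ be any spectrum and let $Y$ be $p$-adically finite.
\begin{enumerate}
\item The map $\Map(X,Y)\to\Map_*(\Oi X,\Oi Y)$ has a retraction which is natural in $X$ and $Y$.
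\item Every pointed map $h:\Oi X\to\Oi Y$ which commutes with transfers is homotopic to $\Oi g$ for a unique $g\in[X,Y]$.
\end{enumerate}
\end{cor}
\begin{proof}
The retraction sends $h$ to $R(h)=\eta_Y^{-1}\circ\Phi_\infty(h)\circ\eta_X$. This proves (1) and the uniqueness in (2). For existence, let $\epsilon:\Si\Oi X\to X$ be the counit and let $\tilde h:\Si\Oi X\to Y$ be adjoint to $h$. The hypothesis reads $h\circ\Oi\epsilon\simeq\Oi\tilde h$. Applying $R$ gives $R(h)\circ\epsilon\simeq\tilde h$, which is adjoint to $\Oi R(h)\simeq h$.
\end{proof}

Since $\Phi_\infty$ is a functor of $\infty$-categories, it can also be applied in families.

\begin{cor}
For $p$-adically finite $Y$ and $d\geq 0$, the map $B\Aut(Y)\to B\Aut_*(\tau_{\geq d}\Oi Y)$ has a retraction. In particular, a $p$-adic stable spherical fibration is determined by the fibration of pointed spaces obtained by applying $\Oi$ to its fibers. \qed
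\end{cor}

\begin{rmk}
Some finiteness is necessary in Theorem \ref{thm:functor}. Let $B$ be the $p$-completion of $\Si B\Sigma_p$. By the Kahn--Priddy theorem \cite{KP}, the transfer $B\to\bS_p$ induces a map $\Oi B\to\tau_{\geq 1}\Oi\bS_p$ which has a section. If $\eta_B$ were an equivalence, the transfer itself would have a section, which is impossible since $B$ is connected. As $B$ is a retract of $\bS_p^{BC_p}$, it also follows that $\Phi_\infty\Oi$ is not a Bousfield localization. This is how Theorem \ref{thm:functor} escapes the result of \cite{CSYTele} quoted above.
\end{rmk}

\subsection{Acknowledgments}
The idea that the Segal conjecture makes the sphere resemble a monochromatic spectrum is due to Yuan \cite{Yuan}. His construction has recently been extended to certain infinite spectra by Subramanian \cite{Sub}, building on \cite{BS}. The Segal conjecture for the circle and for tori goes back to Ravenel \cite{Rav} and Feshbach \cite{Fes}, and we claim no novelty for Proposition \ref{prop:split}. The operator $\Pi$ of Section \ref{sec:dual} is modeled on the Bousfield--Kuhn idempotent studied by Rezk \cite{Rezk}.

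\section{The stable cohomotopy of a torus}\label{sec:torus}

After fixing conventions (\S\ref{sub:conv}), we split off the part of the stable cohomotopy of a torus which comes from free orbits (\S\ref{sub:free}). This is all that Theorem \ref{thm:functor} needs, and the reader may go from there directly to Section \ref{sec:functor}. The remaining two subsections prepare for Theorem \ref{thm:dual}. They study the retraction of the transfer (\S\ref{sub:retraction}) and show that, in a suitable sense, a class on a torus of large rank involves only boundedly many coordinates (\S\ref{sub:bounded}).

\subsection{Conventions}\label{sub:conv}

For a spectrum $X$ and a pointed space or spectrum $E$, we write $X^0(E)$ for the reduced cohomology group. For an unpointed space $B$, we write $X^B=\map(\Si_+B,X)$.

From now on $Y$ denotes a $p$-adically finite spectrum, so that $Y^B\simeq Y\otimes_{\bS_p}\bS_p^B$. If $E$ is finite, then $Y^0(E)$ is a finitely generated $\Z_p$-module and hence compact. Filtered limits of compact abelian groups are exact. Thus, for general $E$, the group $Y^0(E)$ is the limit of the groups $Y^0(E')$ over the finite $E'$ mapping to $E$. We give it the resulting profinite topology. Maps in the variable $E$ induce continuous homomorphisms, and $Y^0$ takes filtered colimits to limits.

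We will twice use the following standard fact.

\begin{lem}\label{lem:tower}
Let $\{C_m\}$ be a tower of connective spectra such that the tower $\{H_i(C_m;\F_p)\}$ is pro-zero for every $i$. Then $\lim_m(C_m)^\wedge_p=0$.
\end{lem}
\begin{proof}
We have $\pi_i(C_m/p)=\pi_i(C_m\otimes\tau_{\leq i}(\bS/p))$, and $\tau_{\leq i}(\bS/p)$ is a finite extension of shifts of $H\F_p$. So the tower $\{\pi_i(C_m/p)\}$ is pro-zero.
\end{proof}

\subsection{The free summand}\label{sub:free}

\begin{ntn}
Let $\bT^n=(S^1)^n$, and let $G_m\subset\bT^n$ be the subgroup of elements killed by $p^m$. We put
\[
W_n=S^n\wedge B\bT^n_+,
\]
so that $W_n=W_1^{\wedge n}$. The group $\GL_n(\Z)$ acts on $W_n$ through the factor $B\bT^n$. The topological abelian group $B\bT^n$ acts by translation on itself, and hence on $W_n$. It also acts by translation on $B(\bT^n/H)$ for each $H\leq G_1$, compatibly with the quotient maps.
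\end{ntn}

The \emph{transfer} $t_n\in\bS^0(W_n)=\pi_n\bS^{B\bT^n}$ is the class of the map
\[
S^n\simeq(\Si_+\bT^n)^{h\bT^n}\to\bS^{h\bT^n}.
\]
It is the external product of $n$ copies of $t_1$, and $g^*t_n=\det(g)\,t_n$ for $g\in\GL_n(\Z)$. Since $\Si W_n$ is the free $B\bT^n$-spectrum on $S^n$, the transfer extends uniquely to a $B\bT^n$-equivariant map
\[
\Nm:\Si W_n\to\bS^{B\bT^n}.
\]
This is the usual norm map \cite[\S I.4]{NS}. Indeed, the usual norm is natural for self-equivalences of the space $B\bT^n$, so it is equivariant for translations, and its restriction to the fiber $S^n$ is $t_n$.

For a finite group $G$, let $K(\Fin^{BG})$ be the group completion of the groupoid of finite $G$-sets. By the Barratt--Priddy--Quillen theorem, it is obtained by applying $\Si_+$ to the groupoid of transitive $G$-sets. We use the Segal conjecture in the following form.

\begin{thm}[Carlsson \cite{Carlsson}, see also \cite{MM}]\label{thm:segal}
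For a finite $p$-group $G$, the natural map $K(\Fin^{BG})^\wedge_p\to\bS_p^{BG}$ is an equivalence.
\end{thm}

This map is natural in $BG$ and compatible with external products. On the summand $\Si_+BG$ of free $G$-sets it is the norm of $G$. We also recall that the restriction of a norm to a subgroup is the norm of the subgroup precomposed with the transfer \cite{LMS}.

\begin{prop}\label{prop:split}
Let $\Gamma$ be a finite $p$-group. There is a decomposition
\[
\bS_p^{B\bT^n\times B\Gamma}\simeq\bigoplus_{H\leq G_1}M_H
\]
which identifies the diagram $H\mapsto\bS_p^{B(\bT^n/H)\times B\Gamma}$ with the diagram of inclusions $H\mapsto\bigoplus_{H'\supseteq H}M_{H'}$. If $\Gamma$ is trivial, then the norm maps $(\Si W_n)^\wedge_p$ by an equivalence onto the summand $M_0$.
\end{prop}
\begin{proof}
The map $\colim_mB(G_m/H)\to B(\bT^n/H)$ is a mod $p$ homology equivalence. So Theorem \ref{thm:segal} gives
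\[
\bS_p^{B(\bT^n/H)\times B\Gamma}\simeq\lim_mK(\Fin^{B(G_m/H\times\Gamma)})^\wedge_p,
\]
naturally in $H$. For $m\geq1$, consider the $(G_m\times\Gamma)$-sets in which the stabilizer in $G_1$ of every point is exactly $H$, and let $M_{H,m}$ be their $p$-completed group completion. Since $G_1$ is central, every $(G_m\times\Gamma)$-set is canonically a disjoint union of such sets, one for each $H\leq G_1$. This decomposition is preserved by restriction to $G_{m-1}\times\Gamma$. A subgroup $H$ acts trivially precisely when only the pieces with $H'\supseteq H$ occur. The first claim follows, with $M_H=\lim_mM_{H,m}$.

Now let $\Gamma$ be trivial. A $G_m$-set is free if and only if $G_1$ acts freely. Thus $M_{0,m}=(\Si_+BG_m)^\wedge_p$, and the transition maps are transfers. The restriction of $\Nm$ to $G_m$ is the transfer $\Si W_n\to\Si_+BG_m$ followed by the inclusion of $M_{0,m}$. The components of $\Nm$ in $M_H$ for $H\neq0$ therefore vanish at each finite stage, and so they vanish by \S\ref{sub:conv}.

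By Lemma \ref{lem:tower}, it remains to see that the transfers induce a pro-isomorphism
\[
\widetilde H_*(W_n;\F_p)\to\{H_*(BG_m;\F_p)\}_m.
\]
The K\"unneth formula reduces this to $n=1$. In that case the transition maps are isomorphisms in odd degrees and zero in even degrees. By the Gysin sequence, $\widetilde H_*(W_1;\F_p)$ maps isomorphically onto the odd part.
\end{proof}

\begin{dfn}
A class in $X^0(A\wedge W_n)$ is \emph{inflated} if it is pulled back from $A\wedge S^n\wedge B(\bT^n/H)_+$ for some nonzero $H\leq G_1$.
\end{dfn}

Thus every class coming from a summand $M_H$ with $H\neq 0$ is inflated.

\subsection{The retraction of the transfer}\label{sub:retraction}

\begin{cnstr}\label{cnstr:r}
By Proposition \ref{prop:split}, the norm identifies the cofiber of $\bS_p^{B(S^1/C_p)}\to\bS_p^{BS^1}$ with $(\Si W_1)^\wedge_p$. Collapsing $BS^1$ to a point, we obtain a map
\[
\bS_p^{BS^1}\to(\Si W_1)^\wedge_p\to\Sigma\bS_p.
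\]
It is $BS^1$-equivariant for the trivial action on the target. After tensoring with $Y$ over $\bS_p$, it induces a homomorphism
\[
r:Y^0(A\wedge W_1)\to Y^0(A),
\]
natural in $Y$ and in the pointed space or spectrum $A$. We let $r_n:Y^0(A\wedge W_n)\to Y^0(A)$ be the $n$-fold iterate of $r$, starting with the last coordinate.
\end{cnstr}

\begin{lem}\label{lem:r}\hfill
\begin{enumerate}
\item $r_n(y\times t_n)=y$ for all $y\in Y^0(A)$.
\item $r_n$ vanishes on inflated classes.
\item $r_n$ is continuous.
\item If $A$ is finite, then $r_n\circ g^*=\det(g)\,r_n$ for all $g\in\GL_n(\Z)$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) holds by construction.

For (2), we argue by induction on $n$, and we may assume that $H$ has order $p$. If $H$ lies in the last circle, then $r$ kills the class by construction. Otherwise $H$ is the graph of a character of a subgroup $\bar H\leq\bT^{n-1}$ of order $p$. Extend this character to $\chi:\bT^{n-1}\to S^1$. The automorphism $(a,b)\mapsto(a,b+\chi(a))$ acts on $B\bT^{n-1}\times BS^1$ as a family of translations of the second factor. By the equivariance in Construction \ref{cnstr:r}, pulling back along it does not change the value of $r$. We may therefore assume that $H=\bar H\times 0$. By naturality, $r$ then takes our class to one inflated from $\bT^{n-1}/\bar H$, and this is killed by $r_{n-1}$.

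For (3), it suffices by naturality to treat $n=1$ and finite $A$. The inflated classes then form a closed subgroup, being the continuous image of a compact group. The quotient is a finitely generated $\Z_p$-module by Proposition \ref{prop:split}, and $r$ factors through it by a $\Z_p$-linear map.

For (4), Proposition \ref{prop:split} shows that $Y^0(A\wedge W_n)$ is generated by inflated classes and the image of the norm. Since $g^*$ preserves inflated classes, both sides vanish on them. The norm of $\bT^n$ is the external product of the norms of its circles, so $r_n\circ\Nm$ is induced by collapsing $B\bT^n$ to a point. Finally, $g^*\circ\Nm=\det(g)\Nm\circ Bg^{-1}$, because $\Nm$ is the equivariant extension of $t_n$.
\end{proof}

\subsection{Classes on tori of large rank}\label{sub:bounded}

\begin{prop}\label{prop:bounded}
Let $F$ be a finite spectrum, $\Gamma$ a finite $p$-group, and $X$ a retract of $F\otimes\bS_p^{B\Gamma}$. Let $A$ be a finite pointed complex. Then there is an integer $k$ such that, for all $n\geq k$, the group $X^0(A\wedge W_n)$ is generated by inflated classes and classes of the form
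\[
g^*(w\times t_{n-k}),\qquad g\in\GL_n(\Z),\quad w\in X^0(A\wedge W_k).
\]
\end{prop}
\begin{proof}
The statement passes to retracts, and the dual of $A$ can be absorbed into $F$. So we must consider the group $\pi_n(F\otimes\bS_p^{B\bT^n\times B\Gamma})$. By Proposition \ref{prop:split}, it is enough to treat classes in $\pi_n(F\otimes M_0)$.

Write $|\Gamma|=p^e$. The spectrum $M_{0,m}$ is built from the orbits $(G_m\times\Gamma)/L$ with $L\cap G_m=0$. Such an $L$ embeds in $\Gamma$. Its image $J$ in $\bT^n$, which depends only on the orbit, therefore has order at most $p^e$. In particular $L\subset G_e\times\Gamma$, so for $m>e$ restriction to $G_{m-1}\times\Gamma$ does not change stabilizers. Sorting orbits by $J$, we obtain a finite decomposition
\[
M_0\simeq\bigoplus_JN_J,\qquad N_J=\lim_mN_{J,m}.
\]

Fix $J$, and assume that $n\geq e$. Since $J$ is generated by $e$ elements, some element of $\GL_n(\Z)$ carries it into the first factor of $\bT^n=\bT^e\times\bT^{n-e}$. Our list of generators is stable under $\GL_n(\Z)$, so we may assume that $J\subset\bT^e$. Write $G_m=G_m'\times G_m''$ accordingly. Each orbit contributing to $N_{J,m}$ is the product of an orbit of $G'_m\times\Gamma$ with the free orbit $G_m''$, and its automorphism group splits in the same way. Hence the external product gives equivalences
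\[
N_{J,m}\simeq(N'_{J,m}\otimes\Si_+BG_m'')^\wedge_p,
\]
compatible in $m$, where $N'_{J,m}$ is the corresponding spectrum for $\bT^e$.

By the homology calculation in Proposition \ref{prop:split} and Lemma \ref{lem:tower}, the limit is unchanged if we replace $\Si_+BG''_m$ by $\Si W_{n-e}$. The spectra $N'_{J,m}$ are connective and $W_{n-e}$ has finite skeleta, so the limit commutes with smashing with $W_{n-e}$. We conclude that external product with the norm of $\bT^{n-e}$ is an equivalence
\[
N'_J\otimes\Si W_{n-e}\simeq N_J.
\]
Here $N'_J$ is connective, since the homotopy groups of the $N'_{J,m}$ are compact.

Now use the stable splitting
\[
\Si W_{n-e}\simeq\bigoplus_{I\subset\{e+1,\dots,n\}}\Sigma^{n-e}\Si(BS^1)^{\wedge I}.
\]
Choose $c\geq0$ such that $F$ is $(-c)$-connective. The summand of $F\otimes N_J$ indexed by $I$ is $(n-e-c+2|I|)$-connective, so it contributes to $\pi_n$ only if $2|I|\leq e+c$. A class in this summand is, up to sign, the external product of a class on the coordinates $\{1,\dots,e\}\cup I$ with a copy of $t_1$ in each remaining coordinate. After permuting coordinates, it has the required form with $k=2e+c$.
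\end{proof}

\section{The functor $\Phi_\infty$}\label{sec:functor}

Proposition \ref{prop:split} tells us how to recover $\Sigma^nY$ from $Y^{B\bT^n}$: divide out the inflated part, and then take homotopy orbits for the translation action. The diagrams involved make sense with a pointed space in place of $Y$, but the colimits must be formed stably. We form them after passing to highly connected covers, where stable and unstable colimits agree in a range. Since $\Sigma^nY$ begins near degree $n$, for large $n$ this range can be made to contain any given homotopy group of $Y$.

\begin{ntn}
Order the subgroups of $G_1\subset\bT^n$ by reverse inclusion, so that $0$ is terminal. For a diagram of spectra $E$ on this poset, we write
\[
\cof_HE(H)=\mathrm{cofib}\Big(\colim_{H\neq0}E(H)\to E(0)\Big).
\]
We also fix a non-principal ultrafilter $\cU$ on the positive integers. For a sequence of spectra $E_m$, we write $\prod_\cU E_m=\colim_{U\in\cU}\prod_{m\in U}E_m$. This functor is exact, and on homotopy groups it gives the usual ultraproduct.
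\end{ntn}

\begin{cnstr}\label{cnstr:phi}
For $m\geq1$, let $\bT=\bT^{3m}$. For a pointed space $Z$, the spaces $\Map(B(\bT/H),Z)$, pointed by the constant map, form a diagram of pointed spaces with $B\bT$-action. Define
\[
F_m(Z)=\Sigma^{-3m}\Big(\cof_H\ \Si\tau_{\geq2m}\Map(B(\bT/H),Z)\Big)_{hB\bT}
\]
and
\[
\Phi_\infty(Z)=\Big(\prod\nolimits_\cU F_m(Z)\Big)^\wedge_p.
\]
\end{cnstr}

\begin{proof}[Proof of Theorem \ref{thm:functor}]
The fiber of $\tau_{\geq d}Z\to Z$ is $(d-2)$-truncated, and this remains true after applying $\Map(B(\bT/H),-)$. Hence $F_m$ inverts this map when $2m\geq d$, which proves (2).

To construct $\eta$, consider the stable analogue
\[
F'_m(X)=\Sigma^{-3m}\Big(\cof_H\ \tau_{\geq2m}X^{B(\bT/H)}\Big)_{hB\bT}.
\]
The counit of the adjunction $(\Si,\Oi)$ gives a natural map $F_m(\Oi X)\to F'_m(X)$. For a $2m$-connective spectrum $E$, the fiber of $\Si\Oi E\to E$ is $4m$-connective by the Freudenthal suspension theorem. Colimits preserve connectivity, so the fiber of $F_m(\Oi X)\to F'_m(X)$ is $m$-connective. These maps therefore induce an equivalence on ultraproducts.

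The norm gives a natural $B\bT$-equivariant map $\Si W_{3m}\otimes\tau_{\geq-m}X\to X^{B\bT}$. Its source is $2m$-connective, so it lifts uniquely to $\tau_{\geq2m}X^{B\bT}$. This yields an equivariant map
\begin{equation}\label{eqn:nu}
\Si W_{3m}\otimes\tau_{\geq-m}X\to\cof_H\ \tau_{\geq2m}X^{B(\bT/H)}.
\end{equation}
Taking homotopy orbits and desuspending, we obtain a natural map $\nu_m:\tau_{\geq-m}X\to F'_m(X)$. We define $\eta_X$ to be the composite
\begin{equation}\label{eqn:eta}
X\to\prod\nolimits_\cU X\xleftarrow{\ \simeq\ }\prod\nolimits_\cU\tau_{\geq-m}X\xrightarrow{\ \nu\ }\prod\nolimits_\cU F'_m(X)\xleftarrow{\ \simeq\ }\prod\nolimits_\cU F_m(\Oi X)\to\Phi_\infty\Oi X.
\end{equation}

Suppose now that $X$ is $p$-adically finite, and take $m$ so large that $X$ is $(-m)$-connective. By Proposition \ref{prop:split}, the diagram $H\mapsto\tau_{\geq2m}X^{B(\bT/H)}$ is a direct sum indexed by subgroups $H'\leq G_1$. The summand indexed by $H'$ is the left Kan extension of the spectrum $\tau_{\geq2m}(X\otimes_{\bS_p}M_{H'})$ from the object $H'$. It contributes nothing to $\cof_H$ unless $H'=0$. The target of \eqref{eqn:nu} is therefore $\tau_{\geq2m}(X\otimes_{\bS_p}M_0)$.

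The norm identifies $X\otimes_{\bS_p}M_0$ with the $p$-completion of $\Si W_{3m}\otimes X$, which is already $2m$-connective. So \eqref{eqn:nu} is a $p$-adic equivalence, and hence so is $\nu_m$. The first map in \eqref{eqn:eta} is also a $p$-adic equivalence, because $X/p$ has finite homotopy groups. Thus $\eta_X$ is a $p$-adic equivalence between $p$-complete spectra, which proves (1).
\end{proof}

\section{Spanier--Whitehead duals}\label{sec:dual}

For a general spectrum $X$ we have no description of $X^{B\bT^n}$, so we cannot compute $\Phi_\infty\Oi X$. Instead, we study an operator which turns unstable maps into stable ones (\S\ref{sub:stab}), and show that it respects composition (\S\ref{sub:comp}). No ultrafilter is used in this section.

\subsection{Stabilizing an unstable map}\label{sub:stab}

For a spectrum $X$, let
\[
\cO(X,Y)=[\Oi X,\Oi Y]_*=Y^0(\Oi X),
\]
a profinite abelian group. We regard $h\in\cO(X,Y)$ as an operation $X^0(A)\to Y^0(A)$, natural in the pointed space $A$. It is additive when $A$ is a suspension.

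\begin{lem}\label{lem:faithful}
The map $\Oi:[X,Y]\to\cO(X,Y)$ is injective.
\end{lem}
\begin{proof}
Suppose that $\Oi g$ is null, so that $g$ vanishes on every map from a suspension spectrum to $X$. Let $x:E\to X$ be a map from a finite spectrum. For large $n$, the spectrum $E\otimes\Si W_n$ is a suspension spectrum. Hence $(gx)\times t_n=g\circ(x\times t_n)=0$, and Lemma \ref{lem:r}(1) gives $gx=0$. By \S\ref{sub:conv}, this implies $g=0$.
\end{proof}

We may thus regard $[X,Y]$ as a closed subgroup of $\cO(X,Y)$.

\begin{cnstr}
Define an endomorphism $\Theta$ of $\cO(X,Y)$ by
\[
(\Theta h)(x)=r\big(h(x\times t_1)\big).
\]
Its iterates are given by $(\Theta^nh)(x)=r_n(h(x\times t_n))$. By Lemma \ref{lem:r}, the operator $\Theta$ is continuous and fixes $[X,Y]$ pointwise. It commutes with composition with maps of spectra, in either variable.
\end{cnstr}

\begin{prop}\label{prop:converge}
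The operators $\Theta^n$ converge uniformly to a continuous homomorphism
\[
\Pi:\cO(X,Y)\to[X,Y].
\]
It is the identity on $[X,Y]$, and it is natural for maps of spectra in both variables.
\end{prop}
\begin{proof}
Let $\cO_n\subset\cO(X,Y)$ be the image of the continuous homomorphism
\[
\Omega^n:\cO(\Sigma^nX,\Sigma^nY)\to\cO(X,Y).
\]
The $\cO_n$ form a decreasing sequence of closed subgroups. Since $X\simeq\colim_n\Sigma^{-n}\Si\Oi\Sigma^nX$, we have $[X,Y]=\lim_n\cO(\Sigma^nX,\Sigma^nY)$. By compactness, $\bigcap_n\cO_n=[X,Y]$.

For every $h$, the operation $\Theta^nh$ lies in $\cO_n$. Indeed, it is obtained by applying $\Omega^n$ to the composite
\[
\Oi\Sigma^nX\xrightarrow{\ t_n\ }\Map(B\bT^n,\Oi X)\xrightarrow{\ h\ }\Map(B\bT^n,\Oi Y)\xrightarrow{\ r_n\ }\Oi\Sigma^nY.
\]

Let $U\subset\cO(X,Y)$ be an open subgroup. The preimage of $U$ under $\Theta-1$ is open and contains $\bigcap_n\cO_n$, so it contains $\cO_N$ for some $N$. Therefore $\Theta^{n+1}h-\Theta^nh\in U$ for all $n\geq N$ and all $h$. As $U$ is a subgroup, it follows that $\Theta^nh-\Theta^Nh\in U$ for all such $n$ and $h$. This proves uniform convergence. The limit takes values in $\bigcap_n\cO_n$, and it inherits the remaining properties from $\Theta$.
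\end{proof}

\subsection{Compatibility with composition}\label{sub:comp}

The main point is that the kernel of $\Pi$ is preserved by composition with arbitrary maps of spaces. We first prove a stronger statement for the spectra of \S\ref{sub:bounded}.

\begin{lem}\label{lem:key}
Let $X$ be as in Proposition \ref{prop:bounded}, and suppose that its homotopy groups are finite. Let $h\in\cO(X,Y)$ satisfy $\Pi(h)=0$, and let $A$ be a finite pointed complex. Then for any sequence of classes $z_n\in X^0(A\wedge W_n)$, the sequence $r_n(h(z_n))$ converges to $0$ in $Y^0(A)$.
\end{lem}
\begin{proof}
Take $k$ as in Proposition \ref{prop:bounded}, and let $n>k$. Since $A\wedge W_n$ is a suspension, the function $z\mapsto r_n(h(z))$ is additive. The operation $h$ commutes with pullback along maps of spaces. In particular, it commutes with $\GL_n(\Z)$ and takes inflated classes to inflated classes. By Lemma \ref{lem:r}, our function therefore vanishes on inflated classes, and is multiplied by $\det(g)$ when $z$ is replaced by $g^*z$. It follows from Proposition \ref{prop:bounded} that there is a class $w_n\in X^0(A\wedge W_k)$ with
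\[
r_n(h(z_n))=r_n\big(h(w_n\times t_{n-k})\big)=r_k\big((\Theta^{n-k}h)(w_n)\big).
\]

As $r_k$ is continuous, it remains to show that $(\Theta^{n-k}h)(w_n)$ converges to $0$ in $Y^0(A\wedge W_k)$. This can be checked on each finite subcomplex $A'\subset A\wedge W_k$. The group $X^0(A')$ is finite, so the restrictions of the $w_n$ take only finitely many values $w$. For each of them, $(\Theta^{n-k}h)(w)$ converges to $\Pi(h)(w)=0$.
\end{proof}

To pass to general spectra, we use that the classes $t_n$ all factor through one space, the base component $Q_0S^0$ of $QS^0$. Stably, this space can be approximated by classifying spaces of finite groups.

\begin{lem}\label{lem:sym}
There are self-maps $e_m$ of $\Si Q_0S^0$ such that $e_m$ factors through $\Si B\Sigma_m$, and such that each map from a finite spectrum to $\Si Q_0S^0$ is fixed by $e_m$ for all large $m$.
\end{lem}
\begin{proof}
The Barratt--Priddy--Quillen theorem gives $\Si Q_0S^0\simeq\colim_m\Si B\Sigma_m$. The transition maps are split injective, by the classical stable splitting of $B\Sigma_m$ \cite{CMT}. Explicitly, summing over $j$-element subsets defines transfers $\Si_+B\Sigma_m\to\Si_+B\Sigma_j$. After projection to $\Si(B\Sigma_j/B\Sigma_{j-1})$ these are compatible in $m$, and by induction they split $\Si_+B\Sigma_m$ as the sum of these quotients for $j\leq m$. Thus $\Si B\Sigma_m$ is a retract of the colimit, and we let $e_m$ be a corresponding idempotent.
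\end{proof}

\begin{prop}\label{prop:comp}
Let $X$ and $X'$ be spectra, let $f:\Oi X\to\Oi X'$ be a pointed map, and let $h\in\cO(X',Y)$. Then
\[
\Pi(h\circ f)=\Pi\big(\Oi\Pi(h)\circ f\big).
\]
\end{prop}
\begin{proof}
Replacing $h$ by $h-\Oi\Pi(h)$, we may assume that $\Pi(h)=0$. We must then show that $\Pi(h\circ f)(x)=0$ for every finite pointed complex $A$ and every $x\in X^0(A)$.

For $n\geq1$, regard $t_n$ as a map of spaces $W_n\to Q_0S^0$, and define
\[
\lambda_n:Y^0(A\wedge Q_0S^0)\to Y^0(A),\qquad\lambda_n(u)=r_n\big((1\wedge t_n)^*u\big).
\]
Extending $u$ by zero on the other components of $QS^0$, we may view it as an element of $\cO(\bS,Y')$, where $Y'=\map(\Si A,Y)$ is again $p$-adically finite. Then $\lambda_n(u)$ is the value of $\Theta^nu$ on $1\in\bS^0(S^0)$. By Proposition \ref{prop:converge}, the $\lambda_n$ converge to a continuous homomorphism $\lambda$.

Let $\iota\in\bS^0(Q_0S^0)$ be the tautological class, and put
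\[
v=f(x\times\iota)\in X'^0(A\wedge Q_0S^0).
\]
By naturality, $(1\wedge t_n)^*h(v)=h(f(x\times t_n))$. Hence
\[
\Pi(h\circ f)(x)=\lambda(h(v)).
\]
View $v$ as a map of spectra $A\wedge\Si Q_0S^0\to X'$, and let $v_m=v\circ(1\wedge e_m)$, with $e_m$ as in Lemma \ref{lem:sym}. On any finite subcomplex of $A\wedge Q_0S^0$, the classes $v_m$ and $v$ agree for large $m$. So $h(v_m)$ converges to $h(v)$. Since $\lambda$ is continuous, it suffices to prove that $\lambda(h(v_m))=0$ for each $m$.

Fix $m$, and let $X_m=A\wedge\Si B\Sigma_m$. The map $v_m$ factors through a map of spectra $b:X_m\to X'$. Thus
\[
\lambda_n(h(v_m))=r_n\big((h\circ\Oi b)(z_n)\big)
\]
for certain classes $z_n\in X_m^0(A\wedge W_n)$. The spectrum $X_m$ is connected with finite homotopy groups, so it is the sum of its $p$-completion and $X_m[1/p]$. The space $\Oi X_m[1/p]$ is mod $p$ acyclic, so every pointed map from it to $\Oi Y$ is null. Since operations are additive on $A\wedge W_n$, we may discard this summand and replace $X_m$ by its $p$-completion.

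Let $\Gamma$ be a Sylow $p$-subgroup of $\Sigma_m$. The spectrum $(\Si B\Sigma_m)^\wedge_p$ is a retract of $(\Si_+B\Gamma)^\wedge_p$ by the transfer, and the latter is a retract of $\bS_p^{B\Gamma}$ by Theorem \ref{thm:segal}. Moreover, $\Pi(h\circ\Oi b)=\Pi(h)\circ b=0$. Lemma \ref{lem:key} therefore applies, and shows that $\lambda_n(h(v_m))$ converges to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dual}]
Given a pointed map $f:\Oi X\to\Oi X'$, define
\[
f^*:[X',Y]\to[X,Y],\qquad f^*g=\Pi(\Oi g\circ f).
\]
This is a homomorphism, natural in $Y$. If $f$ comes from a map of spectra, then $f^*$ is composition with that map, because $\Pi$ fixes stable maps. For a second map $f':\Oi X'\to\Oi X''$ and $g\in[X'',Y]$, Proposition \ref{prop:comp} gives
\[
(f'\circ f)^*g=\Pi(\Oi g\circ f'\circ f)=\Pi\big(\Oi(f'^*g)\circ f\big)=f^*f'^*g.
\]

It remains to realize $f^*$ by a map of spectra. For a finite spectrum $E$, the dual $DE$ is $p$-adically finite and $[X,DE]=[E,DX]$. So $f^*$ is a natural transformation $[E,DX']\to[E,DX]$ of functors on finite spectra. Write $DX'$ as a filtered colimit of finite spectra $E_\alpha$. By the Yoneda lemma, the set of such natural transformations is $\lim_\alpha[E_\alpha,DX]$. By \S\ref{sub:conv}, we have
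\[
\lim_\alpha\,[E_\alpha,DX]=\lim_\alpha\,\bS_p^0(E_\alpha\otimes X)=\bS_p^0(DX'\otimes X)=[DX',DX].
\]
Hence $f^*$ is induced by a unique homotopy class of maps $DX'\to DX$. By uniqueness, the two identities verified above hold for these maps as well.
\end{proof}

\begin{thebibliography}{CSY22}

\bibitem[Bou87]{Bou87} A.~K. Bousfield, \emph{Uniqueness of infinite deloopings for $K$-theoretic spaces}, Pacific J. Math. \textbf{129} (1987).

\bibitem[Bou01]{Bou01} A.~K. Bousfield, \emph{On the telescopic homotopy theory of spaces}, Trans. Amer. Math. Soc. \textbf{353} (2001).

\bibitem[BS24]{BS} R.~Burklund and V.~Subramanian, \emph{A note on the Segal conjecture for large objects}, arXiv:2403.06724.

\bibitem[Car84]{Carlsson} G.~Carlsson, \emph{Equivariant stable homotopy and Segal's Burnside ring conjecture}, Ann. of Math. \textbf{120} (1984).

\bibitem[CMT79]{CMT} F.~R. Cohen, J.~P. May and L.~R. Taylor, \emph{Splitting of some more spaces}, Math. Proc. Cambridge Philos. Soc. \textbf{86} (1979).

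\bibitem[CSY21]{CSYHeight} S.~Carmeli, T.~M. Schlank and L.~Yanovski, \emph{Ambidexterity and height}, Adv. Math. \textbf{385} (2021).

\bibitem[CSY22]{CSYTele} S.~Carmeli, T.~M. Schlank and L.~Yanovski, \emph{Ambidexterity in chromatic homotopy theory}, Invent. Math. \textbf{228} (2022).

\bibitem[Fes87]{Fes} M.~Feshbach, \emph{The Segal conjecture for compact Lie groups}, Topology \textbf{26} (1987).

\bibitem[Fre66]{Freyd} P.~Freyd, \emph{Stable homotopy}, in Proceedings of the Conference on Categorical Algebra (La Jolla, 1965), Springer, 1966.

\bibitem[Hov95]{Hovey} M.~Hovey, \emph{Bousfield localization functors and Hopkins' chromatic splitting conjecture}, in The \v{C}ech Centennial, Contemp. Math. \textbf{181} (1995).

\bibitem[KL79]{KL} D.~Kraines and T.~Lada, \emph{A counterexample to the transfer conjecture}, in Algebraic Topology (Waterloo, 1978), Lecture Notes in Math. \textbf{741} (1979).

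\bibitem[KP78]{KP} D.~S. Kahn and S.~B. Priddy, \emph{The transfer and stable homotopy theory}, Math. Proc. Cambridge Philos. Soc. \textbf{83} (1978).

\bibitem[Kuh89]{Kuhn89} N.~J. Kuhn, \emph{Morava $K$-theories and infinite loop spaces}, in Algebraic Topology (Arcata, 1986), Lecture Notes in Math. \textbf{1370} (1989).

\bibitem[Kuh04]{Kuhn04} N.~J. Kuhn, \emph{Tate cohomology and periodic localization of polynomial functors}, Invent. Math. \textbf{157} (2004).

\bibitem[LMS86]{LMS} L.~G. Lewis, J.~P. May and M.~Steinberger, \emph{Equivariant stable homotopy theory}, Lecture Notes in Math. \textbf{1213}, Springer, 1986.

\bibitem[MM82]{MM} J.~P. May and J.~E. McClure, \emph{A reduction of the Segal conjecture}, in Current Trends in Algebraic Topology, CMS Conf. Proc. \textbf{2} (1982).

\bibitem[MST77]{MST} I.~Madsen, V.~Snaith and J.~Tornehave, \emph{Infinite loop maps in geometric topology}, Math. Proc. Cambridge Philos. Soc. \textbf{81} (1977).

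\bibitem[NS18]{NS} T.~Nikolaus and P.~Scholze, \emph{On topological cyclic homology}, Acta Math. \textbf{221} (2018).

\bibitem[Rav84]{Rav} D.~C. Ravenel, \emph{The Segal conjecture for cyclic groups and its consequences}, Amer. J. Math. \textbf{106} (1984).

\bibitem[Rez06]{Rezk} C.~Rezk, \emph{The units of a ring spectrum and a logarithmic cohomology operation}, J. Amer. Math. Soc. \textbf{19} (2006).

\bibitem[Sub26]{Sub} V.~Subramanian, \emph{The Segal conjecture for large objects and semiadditive lifts}, arXiv:2610.40209.

\bibitem[Yua22]{Yuan} A.~Yuan, \emph{The sphere of semiadditive height 1}, arXiv:2208.12844.

\end{thebibliography}

\end{document}
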